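\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{section}

\def\Q{{\bf Q}} \def\Z{{\bf Z}} \def\A{{\bf A}} \def\B{{\bf B}}
\def\phi{\varphi} \def\epsilon{\varepsilon}
\newcommand{\ovk}{\overline{K}}
\newcommand{\so}{{\mathcal O}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\dr}{{\rm dR}}
\newcommand{\nil}{{\rm nil}}
\newcommand{\eet}{\text{\rm \'et}}
\newcommand{\proeet}{\text{\rm pro\'et}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
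\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\inv}{inv}

\begin{document}
\title{Pro-$p$ anabelian geometry of affinoids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We study \'etale fundamental groups of affinoids of any dimension over a finite extension of $\Q_p$. We prove that every Galois section comes from a unique rational point and that, for a seminormal source, every homomorphism over the Galois group comes from a unique morphism. Both results hold already for the geometrically pro-$p$ groups.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Fix a prime $p$, a finite extension $K$ of $\Q_p$, and a set of primes $\Sigma$ containing $p$. Write $\ovk$ for an algebraic closure of $K$, $C$ for its completion, and $G_K$ for $\Gal(\ovk/K)$. A quasi-compact, separated, geometrically connected $K$-scheme $X$ gives an exact sequence
\begin{equation}\label{fund}
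1\to\Delta_X\to\Pi_X\to G_K\to 1,
\end{equation}
where $\Delta_X$ is the maximal pro-$\Sigma$ quotient of $\pi_1(X_{\ovk})$ and $\Pi_X$ is the corresponding quotient of $\pi_1(X)$.

Grothendieck's anabelian conjectures \cite{Gro} predict that, for suitable $X$, sections of \eqref{fund} come from rational points and homomorphisms to $\Pi_X$ come from morphisms to $X$. Their $p$-adic versions have been studied mostly for hyperbolic curves. Mochizuki \cite{Moc} proved the statement about morphisms for open homomorphisms, even for $\Sigma=\{p\}$. Building on Koenigsmann \cite{Koe} and Pop--Stix \cite{PS}, a recent preprint of OpenAI \cite{OAI} proves the statement about sections for proper curves of genus $\geq 2$, when $\Sigma$ is the set of all primes. That statement is false for $\Sigma=\{p\}$, by Hoshi \cite{Hos}. In higher dimension there are birational results \cite{Pop17} and results for iterated fibrations in curves \cite{SS}.

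The local form of these problems concerns affinoids and formal germs. In dimension one it was studied by Sa\"{\i}di. In \cite{Sa1} he raised the question of the existence of sections for germs without rational points, and showed that open annuli of small radii have no sections. In \cite{Sa2} he showed that a section for a smooth affinoid curve or a germ forces a compactification to have index $1$, and he gave a criterion for the section to come from a point of the compactification.

We settle the local problems in all dimensions:

\begin{theorem}\label{main}
Let $A$ be a commutative Banach $K$-algebra, for example an affinoid algebra, such that $X=\Spec A$ is geometrically connected.
\begin{enumerate}
\item {\rm(Sections)} The natural map
$$X(K)\to\{\text{sections of }\Pi_X\to G_K\}/\Delta_X$$
is bijective.
\item {\rm(Morphisms)} Let $B$ be a seminormal affinoid $K$-algebra such that $Y=\Spec B$ is geometrically connected. The natural map
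$$\Hom_K(Y,X)\to\Hom_{G_K}(\Pi_Y,\Pi_X)/\Delta_X$$
is bijective. In particular, the fundamental group is a fully faithful functor on geometrically connected seminormal affinoids over $K$.
\item {\rm(Nilpotent sections)} Take $\Sigma=\{p\}$ and set $\Pi^{\nil}_X:=\Pi_X/\overline{[\Delta_X,[\Delta_X,\Delta_X]]}$. The natural map
$$X(K)\to\{\text{sections of }\Pi^{\nil}_X\to G_K\}/\Delta_X$$
has a canonical left inverse. In particular, $X$ has a rational point if and only if $\Pi_X^{\nil}\to G_K$ splits.
\end{enumerate}
\end{theorem}

Here $\Delta_X$ acts by conjugation. The homomorphisms in the second claim are not assumed to be open.

The proof reads the ring $A$ off topological representations of $\Pi_X$. A function $f$ defines an extension $e_f$ of the Banach space $C$ by $\Q_p(1)$, which assembles the Kummer classes of $\exp(cf)$ for small $c\in C$. Over $G_K$ such extensions are classified by $K$. Hence a section assigns to $f$ a value $\lambda(f)\in K$, and the main point is to show that $\lambda$ is multiplicative. For that we restrict $e_f$ to a two-dimensional subrepresentation $V\subset C$ that is not de Rham. This gives a class $\epsilon_f\in H^1(\Pi_X,V)$. We prove a reciprocity law: the product $\epsilon_f\cup\epsilon_g\in H^2(\Pi_X,\Q_p(1))$ depends only on $fg$ and, for $X=\Spec K$, it is $\Tr_{K/\Q_p}(fg)$. The first and the third claims follow. The second claim follows from the first and from the analytic variation of the values of $\epsilon_f$.

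\begin{remark}
(1) We know of no earlier proof of the first two claims for an affinoid of positive dimension. We do not use \cite{OAI}, and we do not reprove its theorem on proper curves. Its proof relies on valuations of curves and on covers of degree prime to $p$.

(2) The hypotheses are needed. If $p\notin\Sigma$, the closed unit disc has $\Delta_X=1$. If the residue field of $K$ were algebraically closed, $G_K$ would be projective and \eqref{fund} would always split. The seminormalization $Y^{\rm sn}\to Y$ of an affinoid is a universal homeomorphism, so for a general affinoid $Y$ the right-hand side of the second claim is $\Hom_K(Y^{\rm sn},X)$.

(3) The extensions $e_f$ come from the theory of Banach--Colmez spaces \cite{Col}. For sheaves on perfectoid spaces, functions classify the extensions of ${\mathbb G}_a$ by $\Q_p(1)$; see \cite{LB}, \cite{ALB}. The Galois analog over a point, Proposition \ref{ext}, is due to Fontaine \cite{Fon}, as is the use of finite-dimensional subrepresentations of $C$. Our reciprocity law is of the same kind as Kurihara's formulas for symbols of exponentials \cite{Kur}. Detecting points by classes in $H^2$ of a small quotient goes back to Pop \cite{Pop10} in the birational setting; the third claim has a real precursor in \cite{Wic}.
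\end{remark}

\subsubsection*{Organization of the paper.}
In Section \ref{sec2} we construct the extensions $e_f$. In Section \ref{sec3} we prove the reciprocity law. Section \ref{sec4} contains the proof of Theorem \ref{main} and its applications to formal germs, punctured affinoids, and algebraic varieties.

\subsubsection*{Notation and conventions.}
Rings are commutative and norms are ultrametric. A ring is {\em connected} if it is nonzero and its only idempotents are $0$ and $1$. The letter $L$ denotes a finite extension of $K$ in $\ovk$, and $\Tr:=\Tr_{L/\Q_p}$. We write $\chi$ for the cyclotomic character, fix a compatible system $\zeta$ of primitive $p^n$-th roots of unity, set $t:=\log[\zeta]$, and identify $\Q_p(1)$ with $\Q_pt$.

Homomorphisms of profinite groups, sections, and cochains are continuous. For $1$-cochains and a pairing $\omega$ of their coefficients, we set
$$d\gamma(\sigma,\tau):=\sigma\gamma(\tau)-\gamma(\sigma\tau)+\gamma(\sigma),\qquad (\alpha\cup\beta)(\sigma,\tau):=\omega(\alpha(\sigma),\sigma\beta(\tau)).$$
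We will use Tate's theorem \cite[Sec.~3]{Tate}: for a finite extension $F$ of $\Q_p$,
\begin{equation}\label{tate}
H^0(G_F,C)=F,\quad H^1(G_F,C)=F\log\chi,\quad H^2(G_F,C)=0,
\end{equation}
and $H^i(G_F,C(j))=0$ for all $i$ if $j\neq0$.

\section{Extensions attached to functions}\label{sec2}
We first isolate the properties of universal covers that we need. Then we attach to a function an extension of $C$ by $\Q_p(1)$.

\subsection{$p$-closed algebras}
\subsubsection{Pairs}
For a Banach algebra $R$ with power-multiplicative norm, let $R^{\circ}$ and $R^{\circ\circ}$ be its closed and open unit balls. The following is a variant of the sympathetic algebras of \cite{Col}.

\begin{definition}
A {\em $p$-closed pair} $(R,H)$ consists of:
\begin{itemize}
\item a connected Banach $C$-algebra $R$, with power-multiplicative norm, such that the group $1+R^{\circ\circ}$ is $p$-divisible;
\item a profinite group $H$, with a homomorphism $H\to G_K$, acting continuously on $R$ by semilinear isometric ring automorphisms.
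\end{itemize}
A {\em morphism} $(\mu,\phi):(R,H)\to(R',H')$ is a continuous $C$-algebra map $\mu:R\to R'$ and a homomorphism $\phi:H'\to H$ over $G_K$ such that $\mu(\phi(\sigma)r)=\sigma\mu(r)$.
\end{definition}

For example, $(C,G_L)$ is a $p$-closed pair.

\begin{lemma}\label{perfectoid}
If $(R,H)$ is a $p$-closed pair, then $R$ is perfectoid and $\mu_{p^n}(R)=\mu_{p^n}(C)$.
\end{lemma}
\begin{proof}
The power-bounded elements form the bounded ring $R^{\circ}$. Choose $\varpi\in C$ with $\varpi^{2p}=p$. For $r\in R^{\circ}$, write $1+\varpi^pr=(1+w)^p$ with $w\in R^{\circ\circ}$. Then $w^p\equiv\varpi^pr\bmod pR^{\circ}$. Hence $w/\varpi\in R^{\circ}$ and $(w/\varpi)^p\equiv r\bmod\varpi^pR^{\circ}$. Thus Frobenius is surjective on $R^{\circ}/\varpi^p$, and $R$ is perfectoid \cite[Def.~5.1]{Sch12}. The second claim holds because $R$ is connected and $T^{p^n}-1$ has distinct roots in $C$.
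\end{proof}

\subsubsection{Towers}
\begin{definition}\label{tower}
A {\em tower} $(\wt A,\Pi)$ consists of a profinite group $\Pi$ with a surjection $\sigma\mapsto\bar\sigma$ onto $G_K$, and a connected $\ovk$-algebra $\wt A$ on which $\Pi$ acts semilinearly with open stabilizers, such that:
\begin{enumerate}
\item the rings $\wt A^H$, for $H\subset\Pi$ open, are Banach $K$-algebras, the inclusions between them are closed embeddings, and the maps between them induced by elements of $\Pi$ are continuous;
\item every unit of $\wt A$ is a $p$-th power.
\end{enumerate}
A {\em point} of $\wt A$ is a $\ovk$-algebra map $x:\wt A\to\ovk$. The group $\Pi$ acts on points by $\sigma x:=\bar\sigma\circ x\circ\sigma^{-1}$.
\end{definition}

\begin{example}\label{universal}
Let $X=\Spec A$ be as in Theorem \ref{main} and let $\Spec\wt A\to X$ be the pro-finite-\'etale Galois cover with group $\Pi_X$. Then $(\wt A,\Pi_X)$ is a tower. Indeed, $\wt A^H$ is a finite projective $A$-module, hence a Banach algebra for its canonical topology. All $A$-linear maps between these modules are continuous, and the inclusions are split by the normalized traces. For (2), the $p$-th roots of a unit form a $\mu_p$-torsor over $\Spec\wt A$. This torsor is trivial: since $p\in\Sigma$, the kernel of $\pi_1(X_{\ovk})\to\Delta_X$ has no quotient of order $p$.
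\end{example}

Let $(\wt A,\Pi)$ be a tower. The spectral seminorm $|f|:=\lim_n\|f^n\|^{1/n}$ of a Banach algebra depends only on its topology. So these seminorms glue to a $\Pi$-invariant, power-multiplicative seminorm on $\wt A$, which extends the absolute value of $\ovk$. Let $R$ be the separated completion of $\wt A$. We use the same letter for an element of $\wt A$ and for its image in $R$.

\begin{lemma}\label{completion}
The pair $(R,\Pi)$ is $p$-closed. Every point of $\wt A$ extends to a continuous $C$-algebra map $R\to C$.
\end{lemma}
\begin{proof}
The action is continuous because it is isometric and the elements of $\wt A$ have open stabilizers. If $f\in\wt A^H$ and $|f|<1$, then every power series in $f$ with coefficients in $\Z$ converges in $\wt A^H$. In particular, $1-f$ is a unit.

Let $e\in R$ be an idempotent. Choose $f\in\wt A$ with $|f-e|<1$, so that $\delta:=f^2-f$ satisfies $|\delta|<1$. Let $h\in T\Z[[T]]$ be the solution of $(1+4T)(h-h^2)=T$. Then $e':=f+(1-2f)h(\delta)$ is an idempotent of $\wt A$ and $|e-e'|<1$. Since $(e-e')^3=e-e'$, we get $e=e'\in\{0,1\}$. Thus $R$ is connected.

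An element of $1+R^{\circ\circ}$ is a product $x_0x_1$, with $x_0\in\wt A$, $|x_0-1|<1$, and $x_1\in1+p^3R^{\circ}$. The element $\exp(p^{-1}\log x_1)\in 1+R^{\circ\circ}$ is a $p$-th root of $x_1$. The unit $x_0$ has a $p$-th root $y\in\wt A$. We have $|y|\leq1$ and $(y-1)^p\equiv x_0-1\bmod pR^{\circ}$, so $|y-1|<1$. Hence $1+R^{\circ\circ}$ is $p$-divisible.

Finally, let $x$ be a point. If we had $|x(f)|>|f|$, then $1-f/x(f)$ would be a unit killed by $x$. So $|x(f)|\leq|f|$ for all $f$, and $x$ extends to $R$.
\end{proof}

\subsection{The exponential extension}
Let $(R,H)$ be a $p$-closed pair.

\subsubsection{The period ring}
Set $R^{\flat\circ}:=\varprojlim_{x\mapsto x^p}R^{\circ}$. Since $R$ is perfectoid, Fontaine's map $\theta:W(R^{\flat\circ})\to R^{\circ}$ is surjective and its kernel is generated by the non-zero-divisor $\xi=p-[p^{\flat}]$ (see \cite[Lemma 6.3]{Sch13}). Set
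$$\A_2(R):=W(R^{\flat\circ})/\xi^2,\qquad \B_2(R):=\A_2(R)[1/p].$$
The ring $\A_2(R)$ is an extension of $R^{\circ}$ by $\xi R^{\circ}$. It is therefore $p$-torsion free and $p$-adically complete, and $\B_2(R)$ is a Banach algebra over $\B_2(C)=\B^+_{\dr}/t^2$. The action of $H$ on it is continuous, because $\A_2(R)/p^n$ is a quotient of the discrete $H$-module $W_n(R^{\circ}/p)$. We have an equivariant exact sequence
\begin{equation}\label{b2}
0\to tR\to\B_2(R)\xrightarrow{\theta}R\to0,
\end{equation}
in which $tR\simeq R(1)$ and $tx=t\,\theta(x)$ for $x\in\B_2(R)$.

\begin{lemma}\label{log}
There is a continuous, $\Q_p$-linear, $H$-equivariant map $\ell:R\to\B_2(R)/\Q_pt$, functorial in the pair, such that $\theta\circ\ell={\rm Id}$ and $\ell(r)=\log[x]$ whenever $r\in p^2R^{\circ}$ and $x=(x_0,x_1,\dots)\in R^{\flat\circ}$ satisfies $x_0=\exp(r)$.
\end{lemma}
\begin{proof}
Let $r\in p^2R^{\circ}$. An element $x$ as in the statement exists because $1+R^{\circ\circ}$ is $p$-divisible. By Lemma \ref{perfectoid}, it is unique up to a factor $\zeta^a$, $a\in\Z_p$. We have $[x]=1+p^2\alpha+\xi\beta$ with $\alpha,\beta\in\A_2(R)$, and
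$$\tfrac1n(p^2\alpha+\xi\beta)^n=\tfrac{p^{2n}}{n}\alpha^n+p^{2n-2}\alpha^{n-1}\xi\beta.$$
Hence $\log[x]$ converges in $\A_2(R)$. Since $\log[\zeta^a]=at$, we get an additive equivariant map $p^2R^{\circ}\to\A_2(R)/\Z_pt$, and $\theta(\log[x])=r$. Inverting $p$ gives $\ell$. It is bounded, hence continuous and $\Q_p$-linear.
\end{proof}

\subsubsection{The classes $e_f$}
The line $\Q_pt$ has a closed complement in $\B_2(R)$. So we can choose a continuous $\Q_p$-linear lift $u:R\to\B_2(R)$ of $\ell$. For $\sigma\in H$, set
$$\kappa_\sigma:=\sigma u\sigma^{-1}-u:\quad R\to\Q_p(1).$$
These maps are $\Q_p$-linear and uniformly bounded, and $\kappa_\sigma(r)$ is continuous in $(\sigma,r)$. We have $\kappa_{\sigma\tau}=\kappa_\sigma+\sigma\kappa_\tau\sigma^{-1}$ and
\begin{equation}\label{sigmau}
\sigma(u(r))=u(\sigma r)+\kappa_\sigma(\sigma r),\qquad r\in R.
\end{equation}

Consider the $G_K$-module
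$$D:=\Hom_{\Z_p}(\so_C,\Z_p(1))=\Hom(C/\so_C,\mu_{p^\infty}).$$
It is profinite for the topology of pointwise convergence, and $D[1/p]$ is the space of continuous $\Q_p$-linear maps $C\to\Q_p(1)$. We set
$$E(H):=H^1(H,D)[1/p].$$
Its elements can be viewed as extensions of $C$ by $\Q_p(1)$ in Banach representations of $H$.

\begin{definition}
For $f\in R^H$, let $e_f\in E(H)$ be the class of the cocycle $\sigma\mapsto(c\mapsto\kappa_\sigma(cf))$. Let $k_f\in H^1(H,\Q_p(1))$ be the class of the cocycle $\sigma\mapsto\kappa_\sigma(f)$.
\end{definition}

If $f\in p^2R^{\circ}$, then $k_f$ is the Kummer class of $\exp(f)$, by Lemma \ref{log}.

\begin{lemma}\label{functorial}
The map $f\mapsto e_f$ is $\Q_p$-linear and independent of $u$. For a morphism $(\mu,\phi):(R,H)\to(R',H')$ and $f\in R^H$, we have $\phi^*e_f=e_{\mu(f)}$.
\end{lemma}
\begin{proof}
Linearity is clear. Let $u'$ be a lift chosen for $R'$. The difference $v:=\B_2(\mu)\circ u-u'\circ\mu$ is a continuous linear map $R\to\Q_p(1)$. The cocycles defining $\phi^*e_f$ and $e_{\mu(f)}$ differ by the coboundary of $c\mapsto v(cf)$. The case of the identity morphism gives the independence of $u$.
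\end{proof}

\section{A reciprocity law}\label{sec3}
We now show that the product of two functions is visible on the cup product of their extensions. We then compute the group $E(G_L)$.

\subsection{A representation of dimension two}
\begin{lemma}\label{z}
There exist $\wt z\in\B_2(C)$ and a cocycle $\sigma\mapsto b_\sigma$ of $G_{\Q_p}$ with values in $\Q_p(-1)$, not a coboundary, such that
\begin{equation}\label{zformula}
\sigma(\wt z)=\chi(\sigma)\big(\wt z+b_\sigma+t\log\chi(\sigma)\big),\qquad\sigma\in G_{\Q_p}.
\end{equation}
Here $b_\sigma$ is regarded as an element of $\Q_p$.
\end{lemma}
\begin{proof}
Write $G:=G_{\Q_p}$. By \cite[Ex.~3.9]{BK}, the group $H^1(G,\Q_p(-1))$ has dimension one and $H^1_g(G,\Q_p(-1))=0$; that is, it injects into $H^1(G,\B_{\dr}(-1))$. Hence it injects into $H^1(G,\B^+_{\dr}(-1))$. Tate's theorem and d\'evissage give $H^1(G,t^2\B^+_{\dr}(-1))=0$, so it also injects into $H^1(G,\B_2(C)(-1))$.

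By \eqref{tate} and the sequence \eqref{b2} twisted by $\chi^{-1}$, the last group is the $\Q_p$-line spanned by the class of $t\log\chi$, which is nonzero. We can thus choose $b$ so that $b+t\log\chi$ is the coboundary of some $\wt z\in\B_2(C)(-1)$. This is \eqref{zformula}.
\end{proof}

Set $z:=\theta(\wt z)\in C$. We have $\sigma(z)=\chi(\sigma)(z+b_\sigma)$, and $z\notin\Q_p$ because $b$ is not a coboundary. So
$$V:=\Q_p\oplus\Q_pz\subset C$$
is a representation of dimension two. The alternating form
$$\omega:V\times V\to\Q_p(1),\qquad\omega(1,z)=t,$$
is perfect and equivariant. It identifies $\Hom(V,\Q_p(1))$ with $V$.

Let $(R,H)$ be a $p$-closed pair. Restricting linear maps from $C$ to $V$, we get a natural map $E(H)\to H^1(H,V)$. For $f\in R^H$, let $\epsilon_f$ be the image of $e_f$. It is represented by the cocycle, also denoted $\epsilon_f$, such that
\begin{equation}\label{eps}
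\omega(\epsilon_f(\sigma),v)=\kappa_\sigma(vf),\qquad v\in V.
\end{equation}
Taking $v=1$ and $v=z$ shows that
\begin{equation}\label{eps2}
t\,\epsilon_f(\sigma)=\kappa_\sigma(zf)-z\,\kappa_\sigma(f)\quad\text{in }tC.
\end{equation}

\subsection{Cup products}
\begin{proposition}{\rm(Reciprocity law)}\label{recip}
Let $(R,H)$ be a $p$-closed pair and let $f,g\in R^H$.
\begin{enumerate}
\item The image of $\epsilon_f$ under the inclusion $V\subset C\subset R$ is $f\log\chi\in H^1(H,R)$.
\item In $H^2(H,\Q_p(1))$ we have $\epsilon_f\cup\epsilon_g=k_{fg}\cup\log\chi$. In particular,
\begin{equation}\label{mult}
\epsilon_f\cup\epsilon_g=\epsilon_{fg}\cup\epsilon_1.
\end{equation}
\end{enumerate}
\end{proposition}
\begin{proof}
The element $u(zf)-\wt z\,u(f)$ of $\B_2(R)$ is killed by $\theta$. So it equals $t\,w_f$ for a unique $w_f\in R$. Fix $\sigma\in H$ and abbreviate $\chi(\sigma)$, $b_\sigma$, $\kappa_\sigma$ to $\chi$, $b$, $\kappa$. By \eqref{sigmau} and \eqref{zformula},
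\begin{align*}
\sigma(u(zf))&=\chi\cdot\big(u(zf)+b\,u(f)+\kappa(zf)+b\,\kappa(f)\big),\\
\sigma(\wt z\,u(f))&=\chi\cdot(\wt z+b+t\log\chi)(u(f)+\kappa(f))\\
&=\chi\cdot\big(\wt z\,u(f)+b\,u(f)+z\,\kappa(f)+b\,\kappa(f)+tf\log\chi\big).
\end{align*}
In the last line we used $\kappa(f)\in\Q_pt$, $t^2=0$, and $tx=t\,\theta(x)$. The difference of the left-hand sides is $\chi\, t\,\sigma(w_f)$. Subtracting and using \eqref{eps2}, we find
\begin{equation}\label{key}
\epsilon_f(\sigma)=f\log\chi(\sigma)+\sigma(w_f)-w_f\quad\text{in }R.
\end{equation}
This proves the first claim.

For the second claim, consider the three $1$-cochains with values in $\B_2(R)$
$$\gamma_1(\sigma):=u(f\epsilon_g(\sigma)),\quad\gamma_2(\sigma):=u(fg)\log\chi(\sigma),\quad\gamma_3(\sigma):=(\sigma-1)u(fw_g),$$
and set $\gamma:=\gamma_1-\gamma_2-\gamma_3$. Since $\ell$ is linear and equivariant, the class of $\gamma(\sigma)$ modulo $\Q_pt$ is
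$$\ell\big(f\cdot(\epsilon_g(\sigma)-g\log\chi(\sigma)-(\sigma-1)w_g)\big).$$
This is zero by \eqref{key}. Hence $\gamma$ has values in $\Q_p(1)$. Now \eqref{sigmau}, the cocycle relation for $\epsilon_g$, and \eqref{eps} give
$$d\gamma_1(\sigma,\tau)=\kappa_\sigma\big(f\cdot\sigma\epsilon_g(\tau)\big)=\omega\big(\epsilon_f(\sigma),\sigma\epsilon_g(\tau)\big).$$
Also $d\gamma_2(\sigma,\tau)=\kappa_\sigma(fg)\log\chi(\tau)$ and $d\gamma_3=0$. Therefore, as cochains,
\begin{equation}\label{cochain}
d\gamma=\epsilon_f\cup\epsilon_g-k_{fg}\cup\log\chi.
\end{equation}
Applying this also to the functions $fg$ and $1$ gives \eqref{mult}.
\end{proof}

\subsection{The case of a local field}
We apply the above to the pair $(C,G_L)$. Let $\inv:H^2(G_L,\Q_p(1))\xrightarrow{\sim}\Q_p$ be the invariant map. By local class field theory \cite{Ser}, the cup product of $\log\chi$ with the Kummer class of $x\in\so_L^{\times}$ has invariant $\pm\log{\rm N}_{L/\Q_p}(x)$. The sign depends only on conventions, and we normalize $\inv$ so that it is $+$. Taking $x=\exp(a)$ and using linearity, we get $\inv(k_a\cup\log\chi)=\Tr(a)$ for all $a\in L$. Proposition \ref{recip} then yields
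\begin{equation}\label{trace}
\inv(\epsilon_a\cup\epsilon_{a'})=\Tr(aa'),\qquad a,a'\in L.
\end{equation}

The next result is contained in \cite{Fon}. We give a direct proof in our setting.

\begin{proposition}\label{ext}
The map $L\to E(G_L)$, $a\mapsto e_a$, is bijective.
\end{proposition}
\begin{proof}
It is injective by \eqref{trace}. It remains to show that $\dim_{\Q_p}E(G_L)\leq n:=[L:\Q_p]$.

The discrete module $M:=C/\so_C$ is an increasing union of finite $G_L$-modules. Apply Tate's local duality \cite[Th.~7.2.6]{NSW} to them and pass to the limit; no $\varprojlim^1$ appears since the cohomology groups are finite. We obtain
$$H^1(G_L,D)\simeq\Hom(H^1(G_L,M),\Q_p/\Z_p).$$
We also have the exact sequence
$$H^1(G_L,C)\to H^1(G_L,M)\to H^2(G_L,\so_C).$$
Its last term is killed by a power of $p$. Indeed, as $H^2(G_L,C)=0$, the differential maps the Banach space of $C$-valued $1$-cochains onto the Banach space of $2$-cocycles, and it is therefore open. It follows that the map
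$$H^1(G_L,D)\to\Hom_{\Z_p}(H^1(G_L,C),\Q_p/\Z_p)$$
has a kernel killed by a power of $p$. By \eqref{tate}, its target is isomorphic to $\Q_p^n$.
\end{proof}

\section{Anabelian results}\label{sec4}
We prove here Theorem \ref{main}. We start with a fixed point theorem for towers, which gives the claim about sections. Then we treat nilpotent sections and morphisms, and end with applications.

\subsection{Sections}
\begin{lemma}\label{algebra}
Let $S$ be an $L$-algebra and let $\lambda:S\to L$ be an additive map that is the identity on $L$. Assume that $\Tr(\lambda(f)\lambda(g))=\Tr(\lambda(fg))$ for all $f,g\in S$. Then $\lambda$ is an $L$-algebra map.
\end{lemma}
\begin{proof}
For $a,a'\in L$, the assumption gives
$$\Tr(a'\lambda(af))=\Tr(\lambda(a'af))=\Tr(a'a\lambda(f)).$$
Since the trace form is nondegenerate, $\lambda$ is $L$-linear. Hence
$$\Tr(a\lambda(f)\lambda(g))=\Tr(\lambda(af)\lambda(g))=\Tr(\lambda(afg))=\Tr(a\lambda(fg))$$
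for all $a\in L$, and $\lambda$ is multiplicative.
\end{proof}

\begin{theorem}{\rm(Fixed points)}\label{fixed}
Let $(\wt A,\Pi)$ be a tower and let $s:G_L\to\Pi$ be a homomorphism over $G_K$. Exactly one point of $\wt A$ is fixed by $s(G_L)$.
\end{theorem}
\begin{proof}
Let $G_L$ act on $\wt A$ and on its completion $R$ through $s$. By Lemma \ref{completion}, $(R,G_L)$ is a $p$-closed pair. Set $S:=\wt A^{G_L}$. By Galois descent, $\wt A=S\otimes_L\ovk$. So the fixed points correspond to the $L$-algebra maps $S\to L$.

For $f\in S$, Proposition \ref{ext} gives a unique $\lambda(f)\in L$ such that
$$e_f=e_{\lambda(f)}\quad\text{in }E(G_L).$$
The right-hand side is the same whether it is computed in $C$ or in $R$, by Lemma \ref{functorial}. Thus $\lambda$ is additive and is the identity on $L$. We also have $\epsilon_f=\epsilon_{\lambda(f)}$ in $H^1(G_L,V)$. By \eqref{trace} and \eqref{mult},
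$$\Tr(\lambda(f)\lambda(g))=\inv(\epsilon_f\cup\epsilon_g)=\inv(\epsilon_{fg}\cup\epsilon_1)=\Tr(\lambda(fg)).$$
By Lemma \ref{algebra}, $\lambda$ is an $L$-algebra map. This proves existence.

Conversely, a fixed point $x$ extends to a morphism $(R,G_L)\to(C,G_L)$, by Lemma \ref{completion}. Lemma \ref{functorial} gives $e_f=e_{x(f)}$ for $f\in S$. Hence $x$ restricts to $\lambda$, which proves uniqueness.
\end{proof}

\subsubsection{Proof of Theorem \ref{main}(1)}
Take the tower $(\wt A,\Pi_X)$ of Example \ref{universal}. The points of $\wt A$ above a given $K$-algebra map $A\to\ovk$ form a $\Delta_X$-torsor. So, if $x$ is a point with $x(A)=L$, its stabilizer is the image of a homomorphism $s_x:G_L\to\Pi_X$ over $G_K$. By definition, the class of sections attached to $a\in X(K)$ consists of the $s_x$ for $x$ above $a$.

Let $s$ be a section and let $x$ be its fixed point, given by Theorem \ref{fixed}. Then $x(A)\subset\ovk^{G_K}=K$ and $s=s_x$. This proves surjectivity. If $a,a'\in X(K)$ give the same class, there are points $x,x'$ above them with $s_x=s_{x'}$. Then $x=x'$ by Theorem \ref{fixed}, so $a=a'$.\qed

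\subsubsection{Proof of Theorem \ref{main}(3)}
Write $\Gamma:=\overline{[\Delta_X,[\Delta_X,\Delta_X]]}$, and consider the pair $(R,\Pi_X)$ of the same tower. The group $\Delta_X$ acts trivially on $D$, $V$, and $\Q_p(1)$. So, for $f\in A$, the cocycles $e_f$, $\epsilon_f$, $k_f$ restrict to homomorphisms from $\Delta_X$ to abelian groups. They vanish on $\Gamma$ and descend to $\Pi^{\nil}_X$, and so do all coboundaries with values in these modules.

Let $f,g\in A$. We claim that the cochain $\gamma$ of \eqref{cochain} descends as well. For $\delta,\delta'\in\Delta_X$, formula \eqref{cochain} reads
$$\gamma(\delta\delta')=\gamma(\delta)+\gamma(\delta')-\omega(\epsilon_f(\delta),\epsilon_g(\delta')).$$
Hence $(\epsilon_f,\epsilon_g,\gamma)$ is a homomorphism from $\Delta_X$ to a central extension of $V\times V$ by $\Q_p(1)$. That group is nilpotent of class at most two, so $\gamma$ vanishes on $\Gamma$. For $\sigma\in\Pi_X$ and $\delta\in\Gamma$, formula \eqref{cochain} gives $d\gamma(\sigma,\delta)=0$, that is, $\gamma(\sigma\delta)=\gamma(\sigma)$. This proves the claim. It follows that \eqref{mult} holds in $H^2(\Pi^{\nil}_X,\Q_p(1))$.

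Now let $s$ be a section of $\Pi^{\nil}_X\to G_K$. Using Proposition \ref{ext}, define $\lambda_s:A\to K$ by $s^*e_f=e_{\lambda_s(f)}$. This map is additive and depends only on the conjugacy class of $s$. It is the identity on $K$, because $e_a$ is inflated from $G_K$ for $a\in K$. Pulling \eqref{mult} back along $s$ and using \eqref{trace}, we see that $\lambda_s$ satisfies the assumption of Lemma \ref{algebra}. Thus $\lambda_s\in X(K)$. If $s$ comes from $a\in X(K)$, then $\lambda_s=a$ by Lemma \ref{functorial}.\qed

\subsection{Morphisms}
\subsubsection{Analytic variation of values}
Let $B$ be a reduced affinoid $K$-algebra, with normalization $B^{\rm n}$. In characteristic zero, seminormality is the same as weak normality. So $B$ is seminormal if and only if the sequence
\begin{equation}\label{sn}
0\to B\to B^{\rm n}\xrightarrow{\ h\mapsto h\otimes1-1\otimes h\ }(B^{\rm n}\otimes_BB^{\rm n})_{\rm red}
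\end{equation}
is exact (see \cite{Man}). Normal algebras, in particular smooth ones, are seminormal. The sequence \eqref{sn} commutes with finite \'etale base change, so finite \'etale algebras over a seminormal $B$ are seminormal.

Assume that $Y=\Spec B$ is connected and let $\eta\in H^1(\pi_1(Y),V)$. For a $K$-algebra map $y:B\to L$, the image of $y^*\eta$ in $H^1(G_L,C)$ equals $\eta(y)\log\chi$ for a unique $\eta(y)\in L$, by \eqref{tate}. This {\em value} does not change when $L$ is enlarged.

\begin{proposition}\label{analytic}
If $B$ is seminormal, there is a unique $h\in B$ such that $y(h)=\eta(y)$ for all $y$.
\end{proposition}
\begin{proof}
Uniqueness holds because $B$ is reduced. The ring $B$ is excellent of characteristic zero. By \cite[Th.~1.1]{Tem}, there is a proper birational map $Z_0\to Y$ with $Z_0$ regular. Its relative analytification $Z$ is a smooth rigid space over $K$. By relative GAGA \cite{Kop},
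$$H^0(Z,\so)=H^0(Z_0,\so)=B^{\rm n},$$
and every $K$-algebra map $B^{\rm n}\to\ovk$ lifts to a point of $Z$.

Let $\nu:Z_{\proeet}\to Z_{\eet}$ be the projection. Since $Z$ is smooth over $K$, multiplication by $\log\chi$ is an isomorphism
$$\so_Z\xrightarrow{\sim}{\rm R}^1\nu_*\wh\so_Z$$
(see \cite[Prop.~6.16, Cor.~6.19, Rem.~6.20]{Sch13}). The class $\eta$ defines an extension of $\Q_p$ by $V$ in local systems on $Z$. The inclusion $V\subset C$ defines a map of sheaves $V\to\wh\so_Z$. Pushing out, we get a class in $H^1(Z_{\proeet},\wh\so_Z)$. Its image in $H^0(Z,{\rm R}^1\nu_*\wh\so_Z)$ is $h\log\chi$ for some $h\in B^{\rm n}$.

This class is equal to $h\log\chi$ locally for the \'etale topology. Pulling back to a point $y'\in Z(L)$ above $y:B\to L$, and enlarging $L$ if necessary, we find $h(y')=\eta(y)$. Therefore two maps $B^{\rm n}\to\ovk$ that agree on $B$ take the same value on $h$. So $h\otimes1-1\otimes h$ vanishes at all $\ovk$-points of the affinoid algebra $B^{\rm n}\otimes_BB^{\rm n}$, and it is nilpotent. By \eqref{sn}, $h\in B$.
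\end{proof}

\subsubsection{Proof of Theorem \ref{main}(2)}
Let $(\wt A,\Pi_X)$ and $(\wt B,\Pi_Y)$ be the towers of Example \ref{universal}. A $K$-algebra map $A\to B$ extends to a $\ovk$-algebra map $\mu:\wt A\to\wt B$, unique up to $\Delta_X$. The associated homomorphism $\phi:\Pi_Y\to\Pi_X$ is characterized by
\begin{equation}\label{equiv}
\mu(\phi(\sigma)f)=\sigma\mu(f),\qquad\sigma\in\Pi_Y,\ f\in\wt A.
\end{equation}
Conversely, a map $\mu$ satisfying \eqref{equiv} sends $A$ to $B$. So it suffices to show that, for every $\phi:\Pi_Y\to\Pi_X$ over $G_K$, exactly one $\ovk$-algebra map $\mu$ satisfies \eqref{equiv}.

The ring $\wt B$ is a union of reduced affinoid algebras with finite inclusions. Any $K$-algebra map from one of them to $\ovk$ extends to $\wt B$, and the extension becomes $\ovk$-linear after composing with an element of $G_K$. Hence an element of $\wt B$ is determined by its values at the points of $\wt B$.

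\vskip2mm
{\bf Step 1.} {\em The map on points.}
Let $y$ be a point of $\wt B$. The field $L=y(B)$ is finite over $K$, and the stabilizer of $y$ is $s_y(G_L)$. By Theorem \ref{fixed}, there is a unique point $F(y)$ of $\wt A$ fixed by $\phi(s_y(G_L))$. The stabilizer of $\sigma y$ is $\sigma s_y(G_L)\sigma^{-1}$, so uniqueness gives
\begin{equation}\label{F}
F(\sigma y)=\phi(\sigma)F(y),\qquad\sigma\in\Pi_Y.
\end{equation}
If $\mu$ satisfies \eqref{equiv}, then $y\circ\mu$ is fixed by $\phi(s_y(G_L))$. Hence $y\circ\mu=F(y)$ for all $y$. This shows that there is at most one $\mu$.

\vskip2mm
{\bf Step 2.} {\em Analyticity.}
Let $f\in\wt A$ be fixed by an open subgroup $H\subset\Pi_X$. Set $H':=\phi^{-1}(H)$ and $B':=\wt B^{H'}$. Then $B'$ is a connected seminormal affinoid algebra, and $H'$ is a quotient of $\pi_1(\Spec B')$. Consider the class
$$\eta:=\phi^*\epsilon_f\in H^1(H',V).$$
Let $y$ be a point of $\wt B$ and let $L':=y(B')$, so that $s_y(G_{L'})\subset H'$. If $R$ is the completion of $\wt A$, then $(F(y),\phi\circ s_y)$ is a morphism $(R,H)\to(C,G_{L'})$. By Lemma \ref{functorial},
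$$s_y^*\eta=\epsilon_{F(y)(f)}\quad\text{in }H^1(G_{L'},V).$$
By Proposition \ref{recip}(1) for the pair $(C,G_{L'})$, the value of $\eta$ at $y|_{B'}$ is $F(y)(f)$. Proposition \ref{analytic} now gives an element $\mu(f)\in B'$ such that
\begin{equation}\label{values}
y(\mu(f))=F(y)(f)\quad\text{for all points }y\text{ of }\wt B.
\end{equation}

\vskip2mm
{\bf Step 3.} {\em Conclusion.}
Formula \eqref{values} determines $\mu(f)\in\wt B$. Since each $F(y)$ is a $\ovk$-algebra map, so is $\mu$. Finally, \eqref{F} and \eqref{values} give
$$y\big(\mu(\phi(\sigma)f)\big)=\bar\sigma\big(F(\sigma^{-1}y)(f)\big)=\bar\sigma\big((\sigma^{-1}y)(\mu(f))\big)=y\big(\sigma\mu(f)\big)$$
for all $y$. Hence $\mu$ satisfies \eqref{equiv}.\qed

\subsection{Applications}
The first application answers the question of \cite{Sa1}, in every dimension.

\begin{corollary}{\rm(Formal germs)}
Let $\Lambda$ be a complete noetherian local $\so_K$-algebra of residue characteristic $p$, and assume that $X=\Spec\Lambda[1/p]$ is geometrically connected. Every section of $\Pi_X\to G_K$ comes from a unique point of $X(K)$. If $X(K)$ is empty, there is no section.
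\end{corollary}
\begin{proof}
The ring $\Lambda$ is $p$-adically complete, so $\Lambda[1/p]$ is a Banach $K$-algebra. Apply Theorem \ref{main}(1).
\end{proof}

Next we allow ramification.

\begin{corollary}{\rm(Punctured affinoids)}
Let $A$ be a normal affinoid $K$-algebra with $\Spec A$ geometrically connected. Let $U$ be a nonempty open subscheme of $\Spec A$, or its generic point. Let $\wt A$ be the normalization of $A$ in the pro-cover of $U$ with group $\Pi_U$. The image of any section of $\Pi_U\to G_K$ is contained in the decomposition group of a unique maximal ideal of $\wt A$, and this ideal lies above a $K$-rational point of $\Spec A$.
\end{corollary}
\begin{proof}
The ring $\wt A$ is a domain. The rings $\wt A^H$ are finite over $A$, hence affinoid, and the inclusions between them are closed embeddings. A $p$-th root of a unit of $\wt A$ is integral over $A$ and defines an \'etale $\mu_p$-cover above $U$. As in Example \ref{universal}, it lies in $\wt A$. So $(\wt A,\Pi_U)$ is a tower. Its points correspond equivariantly to the maximal ideals of $\wt A$, and we conclude by Theorem \ref{fixed}.
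\end{proof}

In dimension one, this says that every section comes from a rational point of $U$ or is cuspidal. Finally, we get a local criterion for algebraic varieties of any dimension.

\begin{corollary}{\rm(Algebraic varieties)}
Let $Z$ be a separated, geometrically connected scheme of finite type over $K$. A section of $\Pi_Z\to G_K$ comes from a rational point if and only if, up to conjugation by $\Delta_Z$, it lifts to $\Pi_W$ for some geometrically connected affinoid open $W\subset Z^{\rm an}$.
\end{corollary}
\begin{proof}
If the section lifts, it comes from a point of $W(K)$ by Theorem \ref{main}(1). Conversely, a rational point has a connected affinoid neighborhood, which is geometrically connected because it contains that point.
\end{proof}

In particular, the non-geometric pro-$p$ sections of \cite{Hos} do not lift to the geometrically pro-$p$ fundamental group of any affinoid open of the curve.

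\end{document}
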